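\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,total={450pt,675pt}]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\X}{\mathbb{X}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ca}{\overline{\mathfrak{a}^{+}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\OO}{\mathrm{O}}

\begin{document}
\title[Optimal Schr\"odinger kernel estimates]{Optimal Schr\"odinger kernel estimates on non-compact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the optimal upper bound, jointly in space and time, for the Schr\"odinger kernel on Riemannian symmetric spaces of non-compact type and arbitrary rank. At every point, the reverse inequality holds for all small and all large times, and on average over every dyadic time interval. These bounds follow from asymptotics of the heat kernel at complex times which are uniform on the whole space. As an application, we determine the $L^{q'}\to L^{q}$ norm of the propagator up to constants independent of the time and of $q$. The proof combines a rotation of the spectral contour, a scale-dependent bound for the Harish-Chandra series, and subharmonicity in the complexified space variable.
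\end{abstract}

\maketitle

\section{Introduction}

\subsection{Schr\"odinger and heat kernels}
Let $\X=G/K$ be a Riemannian symmetric space of non-compact type, with rank $\ell$, dimension $d$ and dimension at infinity $D$ (the notation is recalled in Section~\ref{S2}). Denote by $s_t$ and $h_t$ the convolution kernels of $e^{it\Delta}$ and $e^{t\Delta}$. Anker, Meda, Pierfelice, Vallarino and Zhang \cite[Theorem 1.1]{AMPVZ} proved that, for some $N>0$,
\begin{equation}\label{old}
|s_t(x)|\lesssim(1+|x^+|)^{N}e^{-\ip{\rho}{x^+}}
\begin{cases}|t|^{-d/2}&\text{if }0<|t|<1,\\ |t|^{-D/2}&\text{if }|t|\ge1.\end{cases}
\end{equation}
This is sharp in $t$ for fixed $x$, and it suffices for the Strichartz inequality. It is not sharp in $x$. Their argument takes $N>\max\{d,D\}$ in large time and $N=\frac32d+4$ in small time.

The heat kernel is understood much more precisely. Put $k_\alpha=\frac12(m_\alpha+m_{2\alpha})$ and
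\begin{equation}\label{M}
M(\tau,H)=\tau^{-\frac d2}\Big\{\prod_{\alpha\in\Sigma_r^+}(1+\ip{\alpha}{H})\,(1+\tau+\ip{\alpha}{H})^{k_\alpha-1}\Big\}\,e^{-\ip{\rho}{H}}
\end{equation}
for $\tau>0$ and $H\in\ca$. By the work of Anker and Ji \cite{AnJi}, completed by Anker and Ostellari \cite{AnOs},
\[
h_t(x)\asymp M(t,x^+)\,e^{-|\rho|^2t-|x|^2/4t}\qquad\forall\,t>0,\ \forall\,x\in\X.
\]
Near the walls of the Weyl chamber their proofs rely on positivity, through the Harnack inequality and the parabolic minimum principle. These tools are lost at imaginary times.

The analogous bound $|s_t(x)|\lesssim M(|t|,x^+)$ is known in rank one \cite{AnPi,APV}, and for complex $G$, where the kernel is explicit \cite{Gan68}. To our knowledge, \eqref{old} has remained the best estimate on a general symmetric space. The recent bounds of Kuznetsova and Song \cite{KuSo} for kernels, and of Brumley, Marshall, Matz and Peterson \cite{BMMP} for spherical functions, are precise in the space variable. For general $G$, however, they lose powers of the spectral parameter, and the multiplier $e^{-it|\lambda|^2}$ has no decay to absorb this loss.

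\subsection{Statements of main results}
We prove the expected bound on every $\X$ and show that it is optimal.

\begin{theorem}[Pointwise kernel estimates]\label{main}
There exist $T>1$ and $N_0\ge1$ such that the following statements hold, with constants depending only on $\X$.
\begin{enumerate}
\item[(i)] For all $t\in\R^*$ and $x\in\X$,
\[
|s_t(x)|\lesssim M(|t|,x^+).
\]
\item[(ii)] We have $|s_t(x)|\asymp M(|t|,x^+)$ if $|t|\le T^{-1}$, or if $|t|\ge T$, or if $\min_{\alpha\in\Sigma^+}\ip{\alpha}{x^+}\ge T$.
\item[(iii)] For each $x\in\X$ there are at most $N_0$ complex numbers $t_j=t_j(x)$, with $T^{-1}\le|t_j|\le T$, such that
\[
|s_t(x)|\asymp M(|t|,x^+)\prod_j\min\{1,|t-t_j|\}\qquad\forall\,t\in\R^*.
\]
In particular,
\begin{equation}\label{avg}
\frac1t\int_t^{2t}d\tau\,|s_\tau(x)|\asymp M(|t|,x^+)\qquad\forall\,t\in\R^*,\ \forall\,x\in\X.
\end{equation}
\end{enumerate}
\end{theorem}

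\begin{remark}
It follows that \eqref{old} holds if and only if $N\ge\frac12(\max\{d,D\}-\ell)$. Indeed, each factor in the product \eqref{M} increases with $\ip{\alpha}{H}$, so that
\[
M(\tau,H)\lesssim\tau^{-\frac d2}(1+|H|)^{\frac{D-\ell}2}(1+\tau+|H|)^{\frac{d-D}2}e^{-\ip{\rho}{H}}.
\]
For necessity, apply (ii) to $x^+=r\rho$ with $r\to\infty$, first with $t=T^{-1}$ and then with $t=r$.
\end{remark}

\begin{remark}
The $t_j$ are zeros of the analytic continuation of $t\mapsto s_t(x)$. We do not know whether they can reach or approach the real axis. Thus, for $T^{-1}<|t|<T$ and $x^+$ at bounded distance from a wall, the lower bound is proved only in the form (iii).
\end{remark}

Theorem~\ref{main} is deduced from a more precise result. Let $J$ be the Jacobian of the exponential map and let $\bpi(\nu)=\prod_{\alpha\in\Sigma_r^+}\ip{\alpha}{\nu}$. Define $B$ from the Harish-Chandra $\bc$-function by
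\begin{equation}\label{Bdef}
\bc(-i\nu)^{-1}=\mathrm{const.}\,\bpi(\nu)B(\nu),\qquad B(0)=1.
\end{equation}

\begin{theorem}[Uniform asymptotics in complex time]\label{asym}
The function $t\mapsto h_t(x)$ extends holomorphically to $\CC\smallsetminus(-\infty,0]$, and $s_t=h_{it}$. Let $0<\varepsilon<\pi$. Then, uniformly for $|\arg z|\le\pi-\varepsilon$ and $x\in\X$,
\[
e^{|\rho|^2z+\frac{|x|^2}{4z}}\,h_z(x)=
\begin{cases}
(4\pi z)^{-\frac d2}\,J(x^+)^{-\frac12}\,\{1+\OO(|z|)\}&\text{if }0<|z|\le1,\\[4pt]
C_1\,z^{-\frac D2}\,B\big(\frac{x^+}{2z}\big)\,\varphi_0(x)\,\{1+\OO(|z|^{-1})\}&\text{if }|z|\ge1,
\end{cases}
\]
where $C_1>0$ depends only on $\X$.
\end{theorem}

\begin{remark}
For real $z=t\to\infty$, the leading term was found in \cite[Theorem 5.1.1]{AnJi}, assuming that $|x|=\mathrm{o}(t)$ or that $x^+$ moves away from all walls. No such assumption is needed here.
\end{remark}

The precise dependence on $x$ also shows how unitarity at $q=2$ turns into decay of order $|t|^{-D/2}$ for $q>2$. For fixed $q>2$, the upper bounds below are in \cite{AMPVZ}.

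\begin{theorem}[Dispersive properties]\label{disp}
Let $2\le q\le\infty$ and $\gamma=\frac12-\frac1q$. With constants independent of $t$ and $q$,
\[
\|e^{it\Delta}\|_{L^{q'}(\X)\to L^q(\X)}\asymp
\begin{cases}|t|^{-\gamma d}&\text{if }0<|t|\le1,\\ (1+\gamma^2|t|)^{-D/2}&\text{if }|t|\ge1.\end{cases}
\]
\end{theorem}

\subsection{Layout}
Section~\ref{S2} contains the notation and two tools. Lemma~\ref{series} refines Gangolli's estimate \cite{Gan71} of the Harish-Chandra series. It loses a power of the distance to the walls, measured at a scale adapted to the time. Lemma~\ref{wall} removes any such loss by subharmonicity in the space variable. (A maximum principle in the spectral variable is used in \cite{BMMP}.)

Section~\ref{S3} treats large times, then small times, then lower bounds. The contour shift to the saddle point and the integration by parts against $\bpi$ come from \cite{AnJi}, and we also use the classical heat parametrix. Theorem~\ref{disp} is proved in Section~\ref{S4}.

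\section{Preliminaries}\label{S2}

Our references for standard facts are \cite{Hel,GaVa}. We write $a\lesssim b$ if $a\le Cb$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Constants may depend on $\X$ and on a fixed $\varepsilon\in(0,\pi)$. We set $S_\varepsilon=\{z\ne0:|\arg z|\le\pi-\varepsilon\}$ and use principal powers of $z$.

\subsection{Non-compact symmetric spaces}
The group $G$ is connected, non-compact and semisimple with finite center, and $K$ is a maximal compact subgroup. Haar measure is normalized so as to induce the Riemannian measure on $\X$. Let $\fa$ be a Cartan subspace, $\fa^+$ a positive chamber and $W$ the Weyl group. The inner product of $\fa$ is extended bilinearly to $\fa_\CC$, while $|\cdot|$ is the Hermitian norm. For $x\in K(\exp x^+)K$ with $x^+\in\ca$, we put $|x|=|x^+|$.

Let $\Sigma^+$ be the set of positive roots, with multiplicities $m_\alpha$, and let $\rho=\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\alpha\in\fa^+$. Let $\Sigma_r^+$ be the set of indivisible positive roots, $n$ its cardinality, and $\alpha_1,\dots,\alpha_\ell$ the simple roots. Then
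\[
d=\ell+2\sum_{\alpha\in\Sigma_r^+}k_\alpha,\qquad D=\ell+2n.
\]
We shall use the functions
\[
\omega(H)=\min_{\alpha\in\Sigma^+}|\ip{\alpha}{\re H}|,\quad
\Pi(H)=\prod_{\alpha\in\Sigma_r^+}(1+\ip{\alpha}{H}),\quad
J(H)=\prod_{\alpha\in\Sigma^+}\Big(\frac{\sinh\ip{\alpha}{H}}{\ip{\alpha}{H}}\Big)^{m_\alpha}.
\]
The radial density of Haar measure is proportional to $\delta(H)=\prod_{\alpha\in\Sigma^+}(2\sinh\ip{\alpha}{H})^{m_\alpha}$. The function $\delta(H)^{-1/2}=e^{-\ip{\rho}{H}}\prod_{\alpha\in\Sigma^+}(1-e^{-2\ip{\alpha}{H}})^{-m_\alpha/2}$ is holomorphic on $\fa^++i\fa$, where
\begin{equation}\label{delta}
|\delta(H)^{-\frac12}|\lesssim e^{-\ip{\rho}{\re H}}\prod_{\alpha\in\Sigma_r^+}\Big(1+\frac1{\ip{\alpha}{\re H}}\Big)^{k_\alpha}.
\end{equation}
On radial functions we have the classical identity
\begin{equation}\label{conj}
\delta^{\frac12}\circ(\Delta+|\rho|^2)\circ\delta^{-\frac12}=\Delta_\fa-\sum_{\alpha\in\Sigma^+}\frac{g_\alpha}{4\sinh^2\ip{\alpha}{H}},
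\qquad g_\alpha=m_\alpha(m_\alpha+2m_{2\alpha}-2)|\alpha|^2.
\end{equation}

\subsection{Spherical Fourier analysis}
Let $\varphi_\lambda$ be the spherical functions. By \cite{Ank},
\begin{equation}\label{phi0}
\varphi_0(\exp H)\asymp\Pi(H)\,e^{-\ip{\rho}{H}}\qquad\forall\,H\in\ca.
\end{equation}
The shifted heat kernel $p_t=e^{|\rho|^2t}h_t$ is given by
\begin{equation}\label{inv}
p_t(x)=C_0\int_\fa d\lambda\,\frac{e^{-t|\lambda|^2}\varphi_\lambda(x)}{\bc(\lambda)\bc(-\lambda)},
\end{equation}
where the denominator is $W$-invariant. The Gindikin--Karpelevi\v c formula reads
\[
B(\nu)=\prod_{\alpha\in\Sigma_r^+}B_\alpha\Big(\frac{\ip{\alpha}{\nu}}{\ip{\alpha}{\alpha}}\Big),\qquad
B_\alpha(v)=C_\alpha\,\frac{\Gamma(v+\frac{m_\alpha}2)}{\Gamma(v+1)}\,\frac{\Gamma(\frac v2+\frac{m_\alpha}4+\frac{m_{2\alpha}}2)}{\Gamma(\frac v2+\frac{m_\alpha}4)},
\]
with $C_\alpha$ chosen so that $B_\alpha(0)=1$.

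For regular $\lambda\in\fa$ and $H\in\fa^+$, the Harish-Chandra expansion can be written as
\begin{equation}\label{HC}
\varphi_\lambda(\exp H)=\delta(H)^{-\frac12}\sum_{w\in W}\bc(w\lambda)\,e^{i\ip{w\lambda}{H}}\,\Psi(-iw\lambda,H),\qquad
\Psi(\nu,H)=\sum_{\xi\in Q}a_\xi(\nu)\,e^{-\ip{\xi}{H}}.
\end{equation}
Here $Q$ consists of the vectors $\xi=2\sum n_j\alpha_j$ with integers $n_j\ge0$, and we call $\sum n_j$ the height of $\xi$. By \eqref{conj}, the coefficients are the rational functions determined by $a_0=1$, $a_\xi=0$ for $\xi\notin Q$, and
\begin{equation}\label{rec}
\ip{\xi}{\xi+2\nu}\,a_\xi(\nu)=\sum_{\alpha\in\Sigma^+}g_\alpha\sum_{j\ge1}j\,a_{\xi-2j\alpha}(\nu).
\end{equation}
We estimate $B$ and $\Psi$ near the convex cones
\[
\Gamma_\theta=\{\nu\in\fa_\CC:\re(e^{i\theta/2}\nu)\in\ca\}.
\]

\begin{lemma}\label{series}
There exist $r_1,\kappa>0$ such that the following holds uniformly for $|\theta|\le\pi-\varepsilon$. Let $\Gamma'_\theta$ be the open $r_1$-neighborhood of $\Gamma_\theta$. Then $B$ and $\Psi$ are holomorphic for $\nu\in\Gamma'_\theta$ and $H\in\fa^++i\fa$, and
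\begin{equation}\label{Best}
|B(\nu)|\asymp\prod_{\alpha\in\Sigma_r^+}(1+|\ip{\alpha}{\nu}|)^{k_\alpha-1}.
\end{equation}
Moreover,
\begin{equation}\label{Psiest}
\sum_{\xi\in Q}|a_\xi(\nu)|\,e^{-\frac12\ip{\xi}{\re H}}\lesssim\Big(1+\frac1{R\,\omega(H)}\Big)^{\kappa}
\end{equation}
in each of the following cases:
\begin{enumerate}
\item[(a)] $R=1$ and $\nu\in\Gamma'_\theta$;
\item[(b)] $R\ge1$ and $\re(e^{i\theta/2}\nu)\in R\rho+\ca$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\cos\frac\theta2\ge\sin\frac\varepsilon2$. If $r_1$ is small and $\nu\in\Gamma'_\theta$, then $v=\ip{\alpha}{\nu}/\ip{\alpha}{\alpha}$ satisfies $\re\{e^{i\theta/2}(v+\frac14)\}>0$. Hence $|\arg(v+\frac14)|\le\pi-\frac\varepsilon2$. On this closed sector $B_\alpha$ has neither zeros nor poles, and $B_\alpha(v)\sim\mathrm{const.}\,v^{k_\alpha-1}$ at infinity by Stirling's formula. This proves \eqref{Best}.

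Let $\xi$ have height $m\ge1$, so that $|\xi|\asymp\ip{\xi}{\rho}\asymp m$. In both cases, if $r_1$ is small enough,
\[
|\ip{\xi}{\xi+2\nu}|\ge|\xi|^2\cos\tfrac\theta2+2\ip{\xi}{\re(e^{i\theta/2}\nu)}\gtrsim m(m+R).
\]
Let $b_m$ be the sum of $|a_\xi(\nu)|$ over all $\xi$ of height at most $m$. We sum the absolute values in \eqref{rec} over the $\xi$ of height $m$. Only $j\le m$ contributes, and for fixed $\alpha$ the map $(\xi,j)\mapsto\xi-2j\alpha$ is injective. Therefore
\[
b_m-b_{m-1}\le\frac{\kappa}{m+R}\,b_{m-1}
\]
for some constant $\kappa$. Since $b_0=1$, writing $\omega=\omega(H)$ we obtain
\[
b_m\le\Big(1+\frac mR\Big)^\kappa\le\Big(1+\frac1{R\omega}\Big)^\kappa(1+m\omega)^\kappa.
\]
By summation by parts, the left side of \eqref{Psiest} is at most $(1-e^{-\omega})\sum_mb_me^{-m\omega}$. This gives \eqref{Psiest}, because $(1-e^{-\omega})\sum_m(1+m\omega)^\kappa e^{-m\omega}$ is bounded for $\omega>0$. In particular the series $\Psi$ converges locally uniformly, so it is holomorphic.
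\end{proof}

\subsection{Crossing the walls}
We first recall why spherical functions extend to a tube.

\begin{lemma}\label{tube}
There exists $r_0\in(0,1]$ such that $\varphi_\lambda(\exp H)$ extends holomorphically to $(\lambda,H)\in\fa_\CC\times\mathcal T$, where $\mathcal T=\{H\in\fa_\CC:|\im H|<r_0\}$. The extension is $W$-invariant in $H$. For $H$ in a compact subset of $\mathcal T$, it is $\OO(e^{C|\lambda|})$ for some $C$.
\end{lemma}

\begin{proof}
Let $A$ be the Iwasawa projection associated with $G=N(\exp\fa)K$. By \cite[Ch.~IV, Lemma 4.4]{Hel}, for $H_0,Z\in\fa$,
\[
\varphi_\lambda(\exp(H_0+Z))=\int_Kdk\,e^{\ip{-i\lambda+\rho}{A(k\exp(-Z))}}\,e^{\ip{i\lambda+\rho}{A(k\exp H_0)}}.
\]
As $A$ is real analytic and $K$ is compact, the maps $Z\mapsto A(k\exp(-Z))$ extend holomorphically, with a uniform bound, to a complex ball $|Z|<r_0$. This extends $\varphi_\lambda\circ\exp$ to the ball of radius $r_0$ about each real $H_0$. By the identity theorem, these extensions agree on overlaps and define a $W$-invariant function.
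\end{proof}

The next lemma takes the place of the Harnack inequality.

\begin{lemma}\label{wall}
Let $f$ be holomorphic and $W$-invariant on $\mathcal T$. Let $H_0\in\ca$, $0<r<r_0$ and $A,\beta>0$. Assume that
\[
|f(H)|\le A\Big(1+\frac r{\omega(H)}\Big)^{\beta}\qquad\text{whenever }|H-H_0|\le r\text{ and }\re H\in\fa^+.
\]
Then $|f(H_0)|\le C^\beta A$, where $C$ depends only on $\X$.
\end{lemma}

\begin{proof}
Consider the circle $H_\phi=H_0+re^{i\phi}\rho/|\rho|$. For all but finitely many $\phi\in(0,2\pi]$, there is $w\in W$ with $\re(wH_\phi)\in\fa^+$. Since $H_0\in\ca$, we have $\ip{w\re H_\phi}{H_0}\ge\ip{\re H_\phi}{H_0}$, and hence $|wH_\phi-H_0|\le r$. Both $f$ and $\omega$ are $W$-invariant, so
\[
\log|f(H_\phi)|\le\log A+\beta\sum_{\alpha\in\Sigma^+}\log\Big(1+\frac1{|x_\alpha+y_\alpha\cos\phi|}\Big),
\]
where $x_\alpha=\ip{\alpha}{H_0}/r$ and $y_\alpha=\ip{\alpha}{\rho}/|\rho|>0$. The set of $\phi$ with $|x_\alpha+y_\alpha\cos\phi|<s$ has measure $\OO(\sqrt s)$, uniformly in $x_\alpha\in\R$. Thus each logarithm in the sum has a bounded mean over $\phi$. We conclude by the sub-mean value inequality for $\log|f|$.
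\end{proof}

\section{Pointwise estimates of the Schr\"odinger kernel}\label{S3}

Throughout this section, $\theta=\arg z$. Rescaling \eqref{inv}, we define
\begin{equation}\label{cont}
p_z(\exp H)=C_0\,z^{-\frac\ell2}\int_\fa d\mu\,\frac{e^{-|\mu|^2}\,\varphi_{\mu/\sqrt z}(\exp H)}{\bc(\mu/\sqrt z)\,\bc(-\mu/\sqrt z)}.
\end{equation}
Since $\pm i\mu/\sqrt z\in\Gamma_\theta$, Lemmas~\ref{series} and~\ref{tube} show that \eqref{cont} is holomorphic for $z\in\CC\smallsetminus(-\infty,0]$ and $H\in\mathcal T$. This gives the continuation $h_z=e^{-|\rho|^2z}p_z$. For $\re z>0$ it is the kernel of $e^{z\Delta}$, and strong continuity as $\re z\to0$ yields $s_t=h_{it}$.

We study the function
\[
u(z,H)=e^{\frac{\ip{H}{H}}{4z}}\,p_z(\exp H),
\]
which is holomorphic and $W$-invariant in $H\in\mathcal T$. It satisfies $|s_t(x)|=|u(it,x^+)|$.

If $z\in S_\varepsilon$ and $H\in\ca$, then $H/2z\in\Gamma_\theta$. Hence \eqref{phi0} and \eqref{Best} give
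\begin{equation}\label{Meq}
M(|z|,H)\asymp
\begin{cases}
|z|^{-\frac d2}J(H)^{-\frac12}&\text{if }|z|\le1,\\[2pt]
|z|^{-\frac D2}\,|B(\frac H{2z})|\,\varphi_0(\exp H)&\text{if }|z|\ge1.
\end{cases}
\end{equation}

\begin{lemma}\label{rep}
Let $z\in S_\varepsilon$, let $H\in\mathcal T$ with $\re H\in\fa^+$, and let $Y\in\ca+i\fa$. Put
\[
Z=\frac H{2\sqrt z}-Y,\qquad\nu=\frac{Y+i\mu}{\sqrt z},\qquad
\Theta(\nu,H)=\bpi(H-\nabla_\nu)\{B(\nu)\Psi(\nu,H)\}.
\]
Then, for a constant $C_2>0$,
\begin{align}
u(z,H)&=C_2\,z^{-\frac\ell2}\,\delta(H)^{-\frac12}\int_\fa d\mu\,e^{-\ip{\mu+iZ}{\mu+iZ}}\,\bpi(\nu)B(\nu)\Psi(\nu,H)\label{rep1}\\
&=2^{-n}C_2\,z^{-\frac D2}\,\delta(H)^{-\frac12}\int_\fa d\mu\,e^{-\ip{\mu+iZ}{\mu+iZ}}\,\Theta(\nu,H).\label{rep2}
\end{align}
\end{lemma}

\begin{proof}
Assume first that $Y=0$. For $z>0$ and $H\in\fa^+$, insert \eqref{HC} into \eqref{inv}. The $|W|$ terms contribute equally, and the substitution $\lambda=i\nu=-\mu/\sqrt z$ gives \eqref{rep1}. Both sides are holomorphic in $(z,H)$, so the identity persists for the stated $z$ and $H$.

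By Lemma~\ref{series}, $\bpi B\Psi$ is a holomorphic function of $\sqrt z\,\nu$, of polynomial growth, in a neighborhood of $\ca+i\fa$. The Gaussian factor equals
\[
e^{z\ip{\nu}{\nu}-\ip{\nu}{H}+\ip{H}{H}/4z}.
\]
Cauchy's theorem therefore allows us to move $\sqrt z\,\nu$ from $i\fa$ to $Y+i\fa$. This proves \eqref{rep1}.

Finally, $\bpi$ is harmonic and homogeneous of degree $n$, so $\bpi(\nabla_\nu)e^{z\ip{\nu}{\nu}}=(2z)^n\bpi(\nu)e^{z\ip{\nu}{\nu}}$. Integration by parts gives \eqref{rep2}.
\end{proof}

\subsection{Large time kernel estimate}

\begin{theorem}\label{large}
There exists $C_1>0$ such that, for $z\in S_\varepsilon$ with $|z|\ge1$ and for $H_0\in\ca$,
\[
u(z,H_0)=C_1\,z^{-\frac D2}\,B\big(\tfrac{H_0}{2z}\big)\,\varphi_0(\exp H_0)\,\{1+\OO(|z|^{-1})\}.
\]
\end{theorem}

\begin{proof}
Let $|H-H_0|\le r_0/2$ and $\re H\in\fa^+$. Write
\[
\nu_0=\frac{H_0}{2z},\qquad L=\Big(1+\frac1{\omega(H)}\Big)^\kappa,\qquad\Pi=\Pi(H_0).
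\]
By Lemma~\ref{series} and Cauchy's inequalities, every fixed derivative $\partial$ in $\nu$, of order zero or more, satisfies
\begin{equation}\label{der}
|\partial B(\nu)|\lesssim|B(\nu)|,\quad|\partial\Psi(\nu,H)|\lesssim L,\quad|\partial\Theta(\nu,H)|\lesssim|B(\nu)|\,\Pi L\qquad\forall\,\nu\in\Gamma_\theta.
\end{equation}

\medskip\noindent\textbf{Contribution of the saddle point.}
Use \eqref{rep2} with $Y=H_0/(2\sqrt z)$. Then $\nu=\nu_0+i\mu/\sqrt z$ and $|Z|\le|z|^{-1/2}$. The segment $[\nu_0,\nu]$ lies in $\Gamma_\theta$, and on it $|B|\lesssim(1+|\mu|)^d|B(\nu_0)|$ by \eqref{Best}. Taylor's formula gives
\[
\Theta(\nu,H)=\Theta(\nu_0,H)+\tfrac i{\sqrt z}\ip{\mu}{\nabla_\nu\Theta(\nu_0,H)}+\OO\big(|z|^{-1}(1+|\mu|)^{d+2}|B(\nu_0)|\,\Pi L\big).
\]
The Gaussian in \eqref{rep2} has integral $\pi^{\ell/2}$ and first moment $-i\pi^{\ell/2}Z$. With $C_3=2^{-n}\pi^{\ell/2}C_2$, we deduce that
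\begin{equation}\label{saddle}
z^{\frac D2}u(z,H)=C_3\,\delta(H)^{-\frac12}\big\{\Theta(\nu_0,H)+\OO(|z|^{-1}|B(\nu_0)|\,\Pi L)\big\}.
\end{equation}

\medskip\noindent\textbf{Comparison with $\nu=0$.}
We claim that, although $\nu_0$ may be arbitrarily large,
\begin{equation}\label{claim}
\frac{\Theta(\nu_0,H)}{B(\nu_0)}=\Theta(0,H)+\OO(|z|^{-1}\Pi L).
\end{equation}
Number the simple roots so that the numbers $c_j=\ip{\alpha_j}{H_0}$ satisfy $c_1\ge\dots\ge c_\ell$. Let $\Lambda_1,\dots,\Lambda_\ell$ be the dual basis, so that $H_0=\sum c_j\Lambda_j$.

Fix $j$ and let $I=\{\alpha_{j+1},\dots,\alpha_\ell\}$. The corresponding reflection subgroup $W_I$ fixes $V_j=\CC\Lambda_1+\dots+\CC\Lambda_j$ pointwise. Factor $\bpi=\bpi_I\bpi^I$ and $B=B_IB^I$, where the lower index collects the roots in the span of $I$. Let $\Psi_I$ be the part of the series $\Psi$ with $\xi$ in that span. Then $B^I$ is $W_I$-invariant, because $W_I$ permutes the remaining positive roots. By \eqref{rec}, $B_I\Psi_I$ depends on $\nu$ only through the numbers $\ip{\alpha}{\nu}$ with $\alpha\in I$. Set
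\[
\Theta_j=\bpi^I(H)\,\bpi_I(H-\nabla_\nu)\{B\Psi_I\}.
\]

We first show that $\Theta_j/B$ is constant on $V_j\cap\Gamma_\theta$. If $g$ is holomorphic near $\nu\in V_j\cap\Gamma_\theta$, then
\begin{equation}\label{skew}
\bpi_I(\nabla)\{B^Ig\}(\nu)=B^I(\nu)\,\bpi_I(\nabla)g(\nu).
\end{equation}
Indeed, both sides are multiplied by $\det w$ when $g$ is replaced by $g\circ w$ with $w\in W_I$. We may thus assume that $g$ is skew under $W_I$. Then $g$ is divisible by $\bpi_I$, so it vanishes to order at least $\deg\bpi_I$ at $\nu$, and \eqref{skew} follows from the Leibniz rule. Taking $g=e^{-\ip{\cdot}{H}}B_I\Psi_I$, and noting that $B=B^I$ on $V_j$, we get
\[
\Theta_j/B=\bpi^I(H)\,\bpi_I(H-\nabla_\nu)\{B_I\Psi_I\}\qquad\text{on }V_j\cap\Gamma_\theta.
\]
The right side is constant there.

Next, we write
\[
\Theta-\Theta_j=\bpi_I(H-\nabla_\nu)\Big[\big(\bpi^I(H-\nabla_\nu)-\bpi^I(H)\big)\{B\Psi\}+\bpi^I(H)\,B\,(\Psi-\Psi_I)\Big].
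\]
Every root occurring in $\bpi^I$ satisfies $\ip{\alpha}{H_0}\ge c_j$. Hence the operator acting on $B\Psi$ has coefficients $\OO(\Pi/(1+c_j))$. Every $\xi$ occurring in $\Psi-\Psi_I$ satisfies $\frac12\ip{\xi}{\re H}\ge c_j-\OO(1)$. Hence $\Psi-\Psi_I=\OO(e^{-c_j}L)$ on $\Gamma'_\theta$ by \eqref{Psiest}, and the same bound holds for its derivatives on $\Gamma_\theta$. Together with \eqref{der}, this yields
\[
\Big|\nabla_\nu\frac{\Theta-\Theta_j}B\Big|\lesssim\frac{\Pi L}{1+c_j}\qquad\text{on }\Gamma_\theta.
\]

Now put $\nu^{(j)}=(c_1\Lambda_1+\dots+c_j\Lambda_j)/2z$, so that $\nu^{(0)}=0$ and $\nu^{(\ell)}=\nu_0$. The segment $[\nu^{(j-1)},\nu^{(j)}]$ lies in $V_j\cap\Gamma_\theta$ and has length $\OO(c_j/|z|)$. Along it, $\Theta/B$ therefore varies by $\OO(|z|^{-1}\Pi L)$. Summing over $j$ proves \eqref{claim}.

\medskip\noindent\textbf{Conclusion.}
Keep $H$ and $H_0$ fixed and let $z=t\to+\infty$. By \eqref{saddle}, $t^{D/2}u(t,H)$ tends to $C_3\delta(H)^{-1/2}\Theta(0,H)$. By dominated convergence in \eqref{cont}, it also tends to $C_1\varphi_0(\exp H)$, where $C_1$ is a positive multiple of $\int_\fa d\mu\,e^{-|\mu|^2}\bpi(\mu)^2$. These two limits are therefore equal.

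Return to a general $z$ and consider, with $\nu_0$ frozen,
\[
f(H)=z^{\frac D2}u(z,H)-C_1B(\nu_0)\,\varphi_0(\exp H).
\]
This function is holomorphic and $W$-invariant on $\mathcal T$. For $H$ as above, \eqref{saddle}, \eqref{claim} and \eqref{delta} give
\[
|f(H)|\lesssim|z|^{-1}|B(\nu_0)|\,\Pi(H_0)\,e^{-\ip{\rho}{H_0}}\Big(1+\frac1{\omega(H)}\Big)^{\kappa+d}.
\]
By Lemma~\ref{wall} with $r=r_0/2$, and by \eqref{phi0}, we obtain $|f(H_0)|\lesssim|z|^{-1}|B(\nu_0)|\varphi_0(\exp H_0)$.
\end{proof}

\subsection{Small time kernel estimate}
For $H\in\fa$, set
\[
F(z,H)=(4\pi z)^{\frac d2}J(H)^{\frac12}u(z,H).
\]

\begin{theorem}\label{small}
We have $F(z,H)=1+\OO(|z|)$, uniformly for $H\in\fa$ and $z\in S_\varepsilon$ with $|z|\le1$.
\end{theorem}

\begin{proof}
We first bound $F$, then expand it for real times, and finally transfer the expansion to complex times.

\medskip\noindent\textbf{Boundedness of $F$.}
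Let $\sigma=\sqrt{|z|}$ and $H_0\in\ca$. Let $|H-H_0|\le r_0\sigma/2$ and $\re H\in\fa^+$. We use \eqref{rep1} with $Y=H_0/(2\sqrt z)+\rho$. Then $Z=\OO(1)$ and
\[
\re(e^{i\theta/2}\nu)=\sigma^{-1}\re Y\in\sigma^{-1}\rho+\ca.
\]
Case (b) of Lemma~\ref{series}, with $R=\sigma^{-1}$, gives $|\Psi(\nu,H)|\lesssim(1+\sigma/\omega(H))^\kappa$. By \eqref{Best},
\[
|\bpi(\nu)B(\nu)|\lesssim\prod_{\alpha\in\Sigma_r^+}(1+|\ip{\alpha}{\nu}|)^{k_\alpha}
\lesssim(1+|\mu|)^d\,\sigma^{\ell-d}\prod_{\alpha\in\Sigma_r^+}(\sigma+\ip{\alpha}{H_0})^{k_\alpha}.
\]
Since $\ip{\alpha}{\re H}=\ip{\alpha}{H_0}+\OO(\sigma)$, we also have
\[
(\sigma+\ip{\alpha}{H_0})\Big(1+\frac1{\ip{\alpha}{\re H}}\Big)\lesssim(1+\ip{\alpha}{H_0})\Big(1+\frac\sigma{\omega(H)}\Big).
\]
Inserting these bounds and \eqref{delta} into \eqref{rep1}, we find
\[
|u(z,H)|\lesssim\sigma^{-d}J(H_0)^{-\frac12}\Big(1+\frac\sigma{\omega(H)}\Big)^{\kappa+d}.
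\]
Lemma~\ref{wall} with $r=r_0\sigma/2$ yields $|F(z,H_0)|\lesssim1$. By $W$-invariance, this holds on all of $\fa$.

\medskip\noindent\textbf{Expansion for real times.}
By \eqref{conj} and its Euclidean scaling limit, $J^{1/2}\circ(\Delta+|\rho|^2)\circ J^{-1/2}$ acts on radial functions as
\[
\mathcal L=\Delta_\fa+\sum_{\alpha\in\Sigma^+}\frac{m_\alpha}{\ip{\alpha}{H}}\,\partial_\alpha-\Omega,\qquad
\Omega=\sum_{\alpha\in\Sigma^+}\frac{g_\alpha}4\Big(\frac1{\sinh^2\ip{\alpha}{H}}-\frac1{\ip{\alpha}{H}^2}\Big).
\]
Consider the class of real $W$-invariant functions on $\fa$ which extend to bounded holomorphic functions on some tube $|\im H|<r$. It contains $\Omega$, and it is stable under $\mathcal L$. Indeed, derivatives are bounded on smaller tubes, and $\partial_\alpha f/\ip{\alpha}{H}$ is an average of $|\alpha|^{-2}\partial_\alpha^2f$ because $\partial_\alpha f$ vanishes on $\alpha^\perp$. Hence this class contains the functions
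\[
U_0=1,\qquad U_j(H)=\int_0^1ds\,s^{j-1}(\mathcal LU_{j-1})(sH),
\]
which satisfy $(j+\ip{H}{\nabla})U_j=\mathcal LU_{j-1}$. Like all smooth $W$-invariant functions on $\fa$, they define smooth radial functions on $\X$, see \cite{Dad}.

Fix an integer $m\ge1$ and put
\[
E_t=(4\pi t)^{-\frac d2}J^{-\frac12}e^{-\frac{|H|^2}{4t}},\qquad
v_t^\pm=E_t\Big\{\sum_{j<m}t^jU_j\pm At^m\Big\},\qquad A=2\sup_\fa|\mathcal LU_{m-1}|.
\]
From the identity $(\partial_t-\Delta-|\rho|^2)(E_tf)=E_t\,(\partial_t+t^{-1}\ip{H}{\nabla}-\mathcal L)f$ we get
\[
(\partial_t-\Delta-|\rho|^2)v_t^\pm=t^{m-1}E_t\{-\mathcal LU_{m-1}\pm A(m+t\Omega)\}.
\]
This has the sign $\pm$ as long as $t\sup_\fa|\Omega|\le\frac12$. The functions $v_t^\pm$, $\partial_tv_t^\pm$ and $\Delta v_t^\pm$ have Gaussian decay, and $v_t^\pm$ is an approximate identity as $t\to0$. Duhamel's formula and the positivity of the heat kernel thus give $v_t^-\le p_t\le v_t^+$ for such $t$. Consequently, the remainder
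\[
\mathcal R(z)=F(z,H)-\sum_{j<m}z^jU_j(H)
\]
is $\OO(t^m)$ for $z=t\in(0,1]$, uniformly in $H$.

\medskip\noindent\textbf{Expansion for complex times.}
By the first step, applied with $\varepsilon/2$, the remainder $\mathcal R$ is uniformly bounded for $z\in S_{\varepsilon/2}$ with $|z|\le1$. It is enough to consider non-real $z\in S_\varepsilon$ with $|z|\le\frac12$. Apply the two-constants theorem to $\zeta\mapsto\mathcal R(|z|\zeta)$ on the appropriate one of the two domains
\[
\{\zeta:\tfrac12<|\zeta|<2,\ 0<\pm\arg\zeta<\pi-\tfrac\varepsilon2\}.
\]
The harmonic measure of the side $[\frac12,2]$, seen from $e^{i\theta}$, is at least some $\eta>0$ depending only on $\varepsilon$. Hence $\mathcal R(z)=\OO(|z|^{\eta m})$. Choosing $m\ge1/\eta$ finishes the proof.
\end{proof}

Theorems~\ref{large} and~\ref{small} prove Theorem~\ref{asym}. In view of \eqref{Meq}, they imply
\begin{equation}\label{upper}
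|u(z,H)|\lesssim M(|z|,H)\qquad\forall\,z\in S_\varepsilon,\ \forall\,H\in\ca.
\end{equation}
The case $z=it$ is Theorem~\ref{main}(i).

\subsection{Lower bounds}
From now on $\varepsilon=\pi/4$. By Theorem~\ref{asym} and \eqref{Meq}, there is $T_0>1$ such that
\begin{equation}\label{lower}
|u(z,H)|\asymp M(|z|,H)\qquad\text{for }H\in\ca,\ z\in S_{\pi/4},\ |z|\notin(T_0^{-1},T_0).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
It remains to treat $z=it$ with $T_0^{-1}\le|t|\le T_0$, and $H\in\fa^+$ with $\omega(H)$ large. Use \eqref{rep1} with $Y=H/(2\sqrt z)$, so that $Z=0$ and $\nu=\nu_0+i\mu/\sqrt z$ with $\nu_0=H/2z$.

As $\omega(H)\to\infty$, we have $\Psi(\nu,H)=1+\OO(e^{-\omega(H)})$ by \eqref{Psiest}. The quotient $(\bpi B)(\nu)/(\bpi B)(\nu_0)$ is $\OO((1+|\mu|)^d)$. By Stirling's formula it tends to $1$ for each $\mu$, uniformly in $t$. Dominated convergence provides $T\ge T_0$ such that
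\[
|u(it,H)|\asymp\delta(H)^{-\frac12}\,|\bpi(\nu_0)B(\nu_0)|\asymp M(|t|,H)\qquad\text{if }\omega(H)\ge T.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(iii)]
Let $H=x^+$, and consider the simply connected domain and the compact subset
\[
\mathcal U=\{z:\tfrac1{4T_0}<|z|<4T_0,\ |\arg z|<\tfrac{3\pi}4\},\qquad
\mathcal K=\{it:t\in\R,\ \tfrac1{2T_0}\le|t|\le2T_0\}.
\]
On $\mathcal U$ we have $|F(z,H)|\asymp|u(z,H)|/M(|z|,H)$. Fix a conformal map $\psi$ from the unit disc onto $\mathcal U$ with $\psi(0)=T_0^{-1}$. Fix also $a<b<1$ such that $|\psi^{-1}|\le a$ on $\mathcal K$. By \eqref{upper} and \eqref{lower}, the function $f=F(\psi(\cdot),H)$ satisfies $|f|\le C$ and $|f(0)|\ge c>0$, uniformly in $H$.

By Jensen's formula, the number of zeros $\zeta_j$ of $f$ in the disc $|\zeta|<b$, counted with multiplicity, is at most a constant $N_0$. Let $g$ be the quotient of $f$ by the Blaschke product of that disc with these zeros. Then $g$ has no zeros in the disc, $|g|\le C$ there, and $|g(0)|\ge c$. Harnack's inequality for the nonnegative harmonic function $\log(C/|g|)$ shows that $|g(\zeta)|\asymp1$ for $|\zeta|\le a$. For such $\zeta$, the $j$-th Blaschke factor has modulus comparable to $|\zeta-\zeta_j|$, hence to $|\psi(\zeta)-\psi(\zeta_j)|$.

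With $t_j=-i\psi(\zeta_j)$, this proves the two-sided estimate when $it\in\mathcal K$. By \eqref{lower}, we have $T_0^{-1}<|t_j|<T_0$. If $it\notin\mathcal K$, then $|t-t_j|\ge1/(2T_0)$ for all $j$, and the estimate follows from \eqref{lower}.

For \eqref{avg}, note that $M(|\tau|,H)\asymp M(|t|,H)$ when $\tau$ lies between $t$ and $2t$. If $|t|\le1/(2T_0)$, we apply \eqref{lower}. Otherwise, at least half of this interval lies at distance at least $1/(8N_0T_0)$ from every $t_j$, and we apply the estimate just proved.
\end{proof}

\section{Dispersive estimates on symmetric spaces}\label{S4}

We use the following form of the Kunze--Stein phenomenon \cite[Lemma 4.1]{AMPVZ}. For a bi-$K$-invariant function $g$ and $2\le q<\infty$,
\begin{equation}\label{KS}
\|\cdot*\,g\|_{L^{q'}\to L^q}\le\Big\{\int_Gdx\,\varphi_0(x)\,|g(x)|^{\frac q2}\Big\}^{\frac2q}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{disp}]
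Denote the operator norm by $\mathcal N_q(t)$. Since $\mathcal N_2(t)=1$, we may assume that $q>2$.

\medskip\noindent\textbf{Upper bound.}
By Theorem~\ref{main}(i), $\mathcal N_\infty(t)$ is $\OO(|t|^{-d/2})$ for $|t|\le1$ and $\OO(|t|^{-D/2})$ for $|t|\ge1$. Interpolation with $q=2$ settles the case $|t|\le1$ and gives $\mathcal N_q(t)\lesssim1$ for $|t|\ge1$.

We are left with $\gamma^2|t|\ge1$. Then \eqref{Meq} and \eqref{Best} give
\[
|s_t(x)|\lesssim|t|^{-\frac D2}(1+\gamma|x|)^d\,\varphi_0(x).
\]
Suppose that $q\le4$. We have $1+\frac q2=2+q\gamma$, and $\varphi_0(x)\lesssim e^{-c|x|}$ for some $c>0$. Hence, by \eqref{phi0},
\[
\int_Gdx\,\varphi_0(x)^{1+\frac q2}(1+\gamma|x|)^{\frac{qd}2}
\lesssim\int_\fa dH\,(1+|H|)^{2n}(1+\gamma|H|)^{2d}e^{-2c\gamma|H|}\lesssim\gamma^{-D}.
\]
As $2/q\le1$, \eqref{KS} yields $\mathcal N_q(t)\lesssim(\gamma^2|t|)^{-D/2}$. For $q>4$, interpolate between $4$ and $\infty$.

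\medskip\noindent\textbf{Lower bound.}
Pairing $e^{it\Delta}p_\tau$ with $p_\tau$ and using the semigroup property, we get
\begin{equation}\label{test}
\mathcal N_q(t)\ge|u(2\tau+it,0)|\,\|p_\tau\|_{q'}^{-2}\qquad\forall\,\tau>0.
\end{equation}
If $|t|\le1/(3T_0)$, take $\tau=|t|$. Then $|u(2\tau+it,0)|\asymp|t|^{-d/2}$ by \eqref{lower}, while
\[
\|p_\tau\|_{q'}\le\|p_\tau\|_1^{1/q'}\|p_\tau\|_\infty^{1/q}\lesssim|t|^{-\frac d{2q}}.
\]
Thus $\mathcal N_q(t)\gtrsim|t|^{-\gamma d}$.

Otherwise take $\tau=T_0\gamma^{-2}$. Then $|u(2\tau+it,0)|\asymp(\tau+|t|)^{-D/2}$ by \eqref{lower}. By \eqref{upper},
\[
\|p_\tau\|_{q'}^{q'}\lesssim\tau^{-\frac{Dq'}2}\int_{\fa^+}dH\,(1+|H|)^{nq'}\Big(1+\frac{|H|}\tau\Big)^{2d}e^{(2-q')\ip{\rho}{H}-\frac{|H|^2}{4\tau}}.
\]
Here $2-q'\le4\gamma\lesssim\tau^{-1/2}$. Rescaling $H$ by $\sqrt\tau$, and using $\tau^\gamma\asymp1$, we obtain
\[
\|p_\tau\|_{q'}\lesssim\tau^{-\frac D2+\frac n2+\frac\ell{2q'}}=\tau^{-\frac D4+\frac{\ell\gamma}2}\asymp\tau^{-\frac D4}.
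\]
Now \eqref{test} gives $\mathcal N_q(t)\gtrsim(1+|t|/\tau)^{-D/2}\ge(1+\gamma^2|t|)^{-D/2}$. This is the required bound for all $|t|\ge1/(3T_0)$.
\end{proof}

\end{document}
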